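\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{IntroThm}{Theorem}
\newtheorem*{IntroCor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{IntroRemark}{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{IntroNotConv}{Notation and Conventions}
\numberwithin{equation}{section}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sing}{{\mathrm{sing}}}
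\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\cdh}{{\mathrm{cdh}}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\title{Cartier cycles and the Chow ring of a singular variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a reduced, equi-dimensional, quasi-projective scheme over an infinite perfect field. We call a cycle on $X$ \emph{Cartier} if it is the cycle of a perfect complex whose support meets the strata of $X$ properly. We prove a Riemann-Roch theorem without denominators for Cartier cycles of every codimension. If the characteristic is positive, or if the singular locus is affine, we show that Cartier cycles modulo rational equivalence, with $\Q$-coefficients, form a ring isomorphic to $K_0(X)_\Q$. In positive characteristic, the Cartier cycles in Bloch's complex compute $K_i(X)_\Q$ for all $i\ge0$. A normal crossing threefold shows that the hypothesis in characteristic zero cannot be dropped.
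\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a smooth quasi-projective variety $X$, algebraic cycles and vector bundles carry the same information up to torsion. Grothendieck's Riemann-Roch theorem identifies $K_0(X)_\Q$ with the Chow ring $\CH^*(X)_\Q$, and the version without denominators bounds the discrepancy in codimension $n$ by $(n-1)!$ \cite[\S15.3]{Fulton}. Bloch's cycle complex extends the rational identification to the higher $K$-groups \cite{Bloch,L94}.

When $X$ is singular, the usual groups of cycles describe coherent sheaves instead, and they have neither products nor general pullbacks. One would like to single out a subgroup of ``cohomological'' cycles that describes $K_0(X)$. In codimension one these are the Cartier divisors. For 0-cycles the answer is the group of Levine and Weibel \cite{LW}, for which Levine has recently proved the Riemann-Roch theorem \cite{L26}, following work of Biswas and Srinivas on surfaces \cite{BS}. Collino \cite{Collino} treated all codimensions on a variety with a single singular point.

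In these last cases the cycles can be kept off the singular locus, which is no longer possible in general. The introduction of \cite{L26} describes an unpublished attempt at a Chow ring in all codimensions, generated in part by pullbacks of general translates from homogeneous spaces. It also points out that the motivic cohomology $H^{2n}(X,\Z(n))$ of Elmanto and Morrow \cite{EM} has so far been only loosely tied to cycles on $X$. Other constructions leave $X$: Fulton \cite{Fulton75} uses cycles on the smooth varieties to which $X$ maps, and Park \cite{Park} uses cycles on formal neighborhoods of $X$.

Here we work with ordinary cycles on $X$ itself. Let $X$ be a \emph{variety}, by which we mean a reduced, equi-dimensional, quasi-projective scheme over an infinite perfect field $k$. A \emph{stratification} of $X$ is a finite set $\sS$ of irreducible closed subsets that includes the components of $X$ and of $X_\sing$. Suppose that the support of a perfect complex $E$ meets each $S\in\sS$ in codimension $\ge n$. Taking Euler characteristics at the codimension $n$ points of the support gives a cycle $\cyc(E)\in Z^n(X)$. We call such cycles \emph{Cartier}, and we write $\CH^n(X,\sS)$ for the group of Cartier cycles modulo the boundaries of Cartier cycles on $X\times\P^1$.

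Let $\ch_n$ be the projection of $K_0(X)_\Q$ onto its weight $n$ summand $H^{2n}(X,\Q(n))$. Our main result is the following.

\begin{IntroThm}\label{thm:Main}
Let $X$ be a variety with a stratification $\sS$. For each $n\ge0$ there is a unique homomorphism
\[
\rho_n:H^{2n}(X,\Q(n))\to \CH^n(X,\sS)_\Q
\]
sending $\ch_n(E)$ to the class of $\cyc(E)$ for all $E$ as above, and $\rho_n$ is surjective. If $\sS$ is sufficiently fine, then $\rho_n$ is an isomorphism in each of the following cases:
\begin{enumerate}
\item[(a)] $k$ has positive characteristic;
\item[(b)] $X_\sing$ is affine (for example, $X$ is affine);
\item[(c)] $n\le1$ or $n>\dim X_\sing$.
\end{enumerate}
In cases (b) and (c) in characteristic zero, $\rho_n^{-1}$ is induced by an integral cycle class map $\CH^n(X,\sS)\to H^{2n}(X,\Z(n))$.
\end{IntroThm}

\begin{IntroCor}
Suppose that (a) or (b) holds and that $\sS$ is sufficiently fine.
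\begin{enumerate}
\item Intersection of cycles makes $\CH^*(X,\sS)_\Q$ a graded ring. This ring is independent of $\sS$, is contravariant for all morphisms between such varieties, and is isomorphic to $K_0(X)_\Q$.
\item The perfect complexes whose supports meet each $S\in\sS$ in codimension $\ge n$ span the $n$th step of the $\gamma$-filtration on $K_0(X)_\Q$.
\end{enumerate}
\end{IntroCor}

The map $\rho_n$ comes from an integral statement, which holds with no condition on $X$ or $\sS$.

\begin{IntroThm}\label{thm:RRIntro}
Let $E$ be a perfect complex whose support meets each $S\in\sS$ in codimension $\ge n\ge1$. If $[E]=0$ in $K_0(X)$, then $(n-1)!\cdot\cyc(E)=0$ in $\CH^n(X,\sS)$.
\end{IntroThm}

The Cartier cycles on the varieties $X\times\Delta^i$, stratified by products of strata and faces, form a subcomplex $z^n(X,\sS;\bullet)$ of Bloch's complex $z^n(X,\bullet)$. Rationally, the full complex computes $G$-theory. In positive characteristic the subcomplex computes $K$-theory.

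\begin{IntroThm}\label{thm:Higher}
Suppose that $k$ has positive characteristic and that $\sS$ is sufficiently fine. For all $n,i\ge0$ we have
\[
H_i(z^n(X,\sS;\bullet))_\Q\cong H^{2n-i}(X,\Q(n)),
\]
and hence $K_i(X)_\Q\cong\bigoplus_nH_i(z^n(X,\sS;\bullet))_\Q$.
\end{IntroThm}

The first case not covered by Theorem~\ref{thm:Main} is that of curves on a threefold that is singular along a surface, in characteristic zero. Here the conclusion can fail, and no change in the notion of rational equivalence can repair it.

\begin{IntroThm}\label{thm:Example}
Let $k$ be algebraically closed of characteristic zero. There is a projective normal crossing threefold $X$ with the following property. For every stratification $\sS$, there are reduced local complete intersection curves $\Gamma_{00},\Gamma_{01},\Gamma_{10},\Gamma_{11}$ on $X$, meeting all $S\in\sS$ properly, such that $\Gamma_{00}+\Gamma_{11}=\Gamma_{01}+\Gamma_{10}$ as cycles, but
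\[
\ch_2(\sO_{\Gamma_{00}})+\ch_2(\sO_{\Gamma_{11}})\ne\ch_2(\sO_{\Gamma_{01}})+\ch_2(\sO_{\Gamma_{10}}).
\]
In particular, $\rho_2$ is not injective for any $\sS$.
\end{IntroThm}

Representing cohomology by cycles transverse to a stratification is an idea of Goresky \cite{Goresky}. Algebraic cycles with incidence conditions along strata are studied by Friedlander and Ross \cite{FR}. Chow groups built from perfect complexes, without a general position condition, appear in work of Balmer \cite{Balmer}, Klein \cite{Klein} and Yang \cite{Yang}. The example of Dutta, Hochster and McLaughlin \cite{DHM} shows that, without such a condition, codimension of support does not control local Chern characters.

We prove Theorem~\ref{thm:RRIntro} by general translation, as in \cite{BS,L26}, using a homogeneous space that parametrizes exact complexes. The remaining problem is to show that $\cyc(E)$ determines $\ch_n(E)$. For homotopy invariant cohomology this follows from a purity theorem for supports in general position (Proposition~\ref{prop:Purity}), which settles case (a). In characteristic zero there is an error term built from $n$ quasi-coherent complexes on $X_\sing$. When $X_\sing$ is affine we remove these one at a time, each at the cost of one unit of codimension (Proposition~\ref{prop:Affine}).

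\begin{IntroRemark}
The isomorphisms above, and the ring structure, are established only with $\Q$-coefficients. For 0-cycles our group is a quotient of the one in \cite{L26}, by a subgroup killed by $(\dim X-1)!$; see Remarks~\ref{rem:Basic}(3). We do not decide whether this subgroup is zero.
\end{IntroRemark}

\begin{IntroNotConv}
1. The field $k$ is infinite and perfect. Unless we say otherwise, schemes are quasi-projective over $k$.\\[2pt]
2. For $V\subset T$ closed, $K^V_*(T)$ is the $K$-theory of perfect complexes supported in $V$ \cite{TT}. Each element of $K_0^V(T)$ is the class of a bounded complex of vector bundles that is exact off $V$. We enlarge supports without changing notation.\\[2pt]
3. For a class $e$ on $T\times\P^1$, we write $e_0$ and $e_\infty$ for its restrictions to $T\times0$ and $T\times\infty$. By the projective bundle formula, these have the same image in $K_0(T)$.\\[2pt]
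4. A statement holds for \emph{sufficiently fine} $\sS$ if there is a stratification $\sS_0$ such that it holds for all $\sS\supset\sS_0$.
\end{IntroNotConv}

\section{Cartier cycles on a singular variety}

\begin{definition}
Let $X$ be a variety with a stratification $\sS$.\\[5pt]
1. For $V\subset X$ closed, we write $\codim_\sS V\ge n$ if $V\cap S$ has codimension $\ge n$ in $S$ for each $S\in\sS$. In this case every codimension $n$ point of $X$ that lies in $V$ belongs to $X_\reg$.\\[2pt]
2. For such a $V$, define $\cyc:K_0^V(X)\to Z^n(X)$ by
\[
\cyc(E)=\sum_{x\in V,\ \codim x=n}\ \sum_i(-1)^i\operatorname{length}H_i(E_x)\cdot\overline{\{x\}}.
\]
The union of the images of these maps, over all $V$, is the group $Z^n(X,\sS)$ of \emph{Cartier cycles}.\\[2pt]
3. Let $\sS'$ be the stratification of $X\times\P^1$ by the sets $S\times\P^1$, $S\times0$ and $S\times\infty$, for $S\in\sS$. Let $R^n(X,\sS)$ be the group of cycles $\cyc(e_0)-\cyc(e_\infty)$, where $e\in K_0^D(X\times\P^1)$ and $\codim_{\sS'}D\ge n$. Set
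\[
\CH^n(X,\sS)=Z^n(X,\sS)/R^n(X,\sS).
\]
\end{definition}

\begin{remarks}\label{rem:Basic}
1. All multiplicities are computed on the smooth scheme $X_\reg$. In particular, $\cyc(e_0)$ is the usual intersection of $\cyc(e)$ with the divisor $X\times0$. If $X$ is smooth and $\sS$ is its set of components, then $\CH^n(X,\sS)=\CH^n(X)$.\\[2pt]
2. A local complete intersection that meets all strata properly gives a Cartier cycle. A Cartier cycle of codimension one is the cycle of a Cartier divisor, by the construction of \cite{KM}.\\[2pt]
3. Let $d=\dim X$, and let $X^*$ be the union of the strata of dimension $<d$. Then $Z^d(X,\sS)=Z^d(X\setminus X^*)$. By \cite[\S\S1, 2]{L26}, the relations defining Levine's group $\CH^d(X,X^*)$ are generated by graphs of functions on Cartier curves that miss the strata of dimension $\le d-2$. The structure sheaves of these graphs are perfect, so $\CH^d(X,\sS)$ is a quotient of $\CH^d(X,X^*)$. The cycle class map to $K_0(X)$ factors through this quotient. By the main theorem of \cite{L26}, the kernel of the quotient map is therefore killed by $(d-1)!$. We do not use this below.
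\end{remarks}

\begin{lemma}\label{lem:Refine}
Let $X$ be a variety, $g:T\to X$ a morphism with $T$ irreducible, and $\sF$ a coherent sheaf on $X$. For sufficiently fine $\sS$, the following hold for all $n$.\\[5pt]
1. Let $M$ be an affine space or $\P^1$. If a closed subset $V\subset X\times M$ meets $S\times M$ in codimension $\ge n$ for all $S\in\sS$, then its inverse image in $T\times M$ has codimension $\ge n$.\\[2pt]
2. If $\codim_\sS V\ge n$, then $\sF_x$ has depth $\ge n$ at each point $x$ of $V\cap\operatorname{supp}\sF$.
\end{lemma}

\begin{proof}
For (1), use generic flatness to partition $T$ into finitely many integral locally closed subschemes, each flat over the closure of its image. It suffices that $\sS$ contain these closures.

For (2), embed $X$ as a closed subscheme of a smooth scheme $P$. The set $D_j$ of points of $\operatorname{supp}\sF$ at which $\sF$ has projective dimension $\ge j$ over $\sO_P$ is closed, of codimension $\ge j$ in $P$. Suppose that $\sS$ contains the components of all the $D_j$. If $x\in V$ and $\sF_x\neq0$ has projective dimension $j$, then $x\in V\cap D_j$, so $\dim\sO_{P,x}\ge j+n$. The Auslander-Buchsbaum formula now gives the assertion.
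\end{proof}

\section{Motivic cohomology with supports}

We write $\Z(n)$ for the motivic complexes of \cite{EM} and $\Z(n)^\cdh$ for their cdh sheafifications. For $V\subset T$ closed, $H^*_V(T,-)$ is the cohomology of the fiber of restriction to $T\setminus V$. We use the following facts; see \cite[Theorem 1.1, \S\S1.1, 1.2 and \S4]{EM} and \cite{BEM}.

\begin{enumerate}
\item[(M1)] There is a natural multiplicative splitting $K(T)_\Q\simeq\bigoplus_{n\ge0}\Q(n)(T)[2n]$, which on homotopy groups is the decomposition into Adams eigenspaces. Thus
\[
K_i^V(T)_\Q=\bigoplus_nH_V^{2n-i}(T,\Q(n)).
\]
We write $\ch_n$ for the projections. The $\Z(n)$ are Nisnevich sheaves and satisfy the projective bundle formula.

\item[(M2)] On smooth schemes, $\Z(n)$ is classical motivic cohomology. Hence, if $T$ is smooth and $V$ has codimension $\ge n$, then $H^j_V(T,\Z(m))=0$ when $m<n$, and also when $m=n$ and $j\ne2n$. The group $H^{2n}_V(T,\Z(n))$ is the group of codimension $n$ cycles supported in $V$, and under this identification $\ch_n=\cyc$ on $K_0^V(T)$.

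\item[(M3)] $\Z(n)^\cdh$ is $\A^1$-invariant. The map $\Z(n)\to\Z(n)^\cdh$ is an equivalence on smooth schemes. In characteristic $p>0$ it is an equivalence on all schemes after inverting $p$. Sheafifying (M1) gives $KH(T)_\Q\simeq\bigoplus_n\Q(n)^\cdh(T)[2n]$.

\item[(M4)] In characteristic zero, the fiber $C(n)$ of $\Z(n)\to\Z(n)^\cdh$ is given by
\[
C(n)(T)=\cone\bigl(R\Gamma(T,L\Omega^{<n}_{-/\Q})\to R\Gamma_\cdh(T,\Omega^{<n}_{-/\Q})\bigr)[-2].
\]
\end{enumerate}

Let $X$ be a variety and suppose that $\codim_\sS V\ge n$. By (M2), the cycle of $a\in K_0^V(X)_\Q$ is the restriction of $\ch_n(a)$ to $X_\reg$. In particular,
\begin{equation}\label{eqn:CycCh}
\cyc(a)=\cyc(\ch_n(a)).
\end{equation}

\begin{lemma}[A moving lemma]\label{lem:Move}
Let $\sS$ be any stratification of a variety $X$. Each $\alpha\in H^{2n}(X,\Q(n))$ lifts to $H^{2n}_V(X,\Q(n))$ for some $V$ with $\codim_\sS V\ge n$.
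\end{lemma}

\begin{proof}
We may assume that $X$ is connected. Twisting vector bundles by a very ample line bundle and choosing generating sections, we can write $\alpha=f^*\beta$. Here $f:X\to Y$ is a morphism to a product of Grassmannians, homogeneous under a product $G$ of general linear groups, and $\beta\in K_0(Y)_\Q$ is a combination of $G$-equivariant bundles. Then $\alpha=(gf)^*\ch_n(\beta)$ for all $g\in G(k)$.

The class $\ch_n(\beta)\in\CH^n(Y)_\Q$ is supported on a closed subset $Z$ of codimension $\ge n$. By Kleiman's theorem \cite[Theorem 2(i)]{Kleiman} and the density of $G(k)$ in $G$, we can choose $g$ so that $V=(gf)^{-1}(Z)$ has $\codim_\sS V\ge n$.
\end{proof}

\section{Riemann-Roch without denominators}

We prove Theorem~\ref{thm:RRIntro} together with a supplement that is needed in \S\ref{sec:Higher}. Throughout this section $n\ge1$.

\begin{theorem}\label{thm:RR}
Let $X$ be a variety with a stratification $\sS$. Suppose that $\codim_\sS V\ge n$ and that $a\in K_0^V(X)$ has image zero in $K_0(X)$. Then there are a closed subset $D\subset X\times\P^1$ with $\codim_{\sS'}D\ge n$ and a class $e\in K_0^D(X\times\P^1)$ such that
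\[
(n-1)!\cdot\cyc(a)=\cyc(e_0)-\cyc(e_\infty).
\]
Suppose in addition that we are given finitely many irreducible closed subsets $T$ of $X\times(\P^1\setminus\{1\})$, each meeting $V\times\P^1$ in codimension $\ge n$. Then we may choose $D$ so that $D\cap T$ has codimension $\ge n$ in each $T$.
\end{theorem}

We need two facts about complexes. The first is a form of Heller's criterion; compare \cite{Grayson}.

\begin{lemma}\label{lem:Heller}
Let $E$ be a bounded complex of vector bundles on $X$ with $[E]=0$ in $K_0(X)$. There are bounded exact complexes of vector bundles $A$ and $A'$ such that $E\oplus A$ and $A'$ are isomorphic as graded vector bundles.
\end{lemma}

\begin{proof}
Form the group completion of the monoid of bounded graded vector bundles under direct sum, and divide by the classes of those that underlie exact complexes. In the quotient, $[M[1]]=-[M]$ and classes are additive in short exact sequences. The Euler characteristic therefore identifies the quotient with $K_0(X)$.

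It follows that $E\oplus A\oplus M\cong A'\oplus M$ as graded bundles, for some exact complexes $A$, $A'$ and some graded bundle $M$. Now add the cone of the identity of $M$ to both $A$ and $A'$.
\end{proof}

Gillet and Soul\'e \cite[\S4]{GS} construct $\lambda$-operations on the groups $K_0^V(T)$, compatible with pullback and with change of supports. The resulting Adams operation $\psi^j$ multiplies the class of a Koszul complex on $n$ elements by $j^n$. As usual we set $\gamma^n=\sum_{j=1}^n\binom{n-1}{j-1}\lambda^j$.

\begin{lemma}\label{lem:Gamma}
If $\codim_\sS V\ge n$ and $a\in K_0^V(X)$, then
\[
\cyc(\gamma^n(a))=(-1)^{n-1}(n-1)!\cdot\cyc(a).
\]
\end{lemma}

\begin{proof}
We may localize at a codimension $n$ point of $V$. The local ring is regular, so $K_0$ with supports in the closed point is infinite cyclic, generated by a Koszul complex on $n$ elements. All products in this group vanish. Newton's formula then reads $\psi^j=(-1)^{j-1}j\lambda^j$, so $\lambda^j$ is multiplication by $(-1)^{j-1}j^{n-1}$. Finally,
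\[
\sum_{j=1}^n\binom{n-1}{j-1}(-1)^{j-1}j^{n-1}=(-1)^{n-1}(n-1)!.\qedhere
\]
\end{proof}

We now set up the universal situation. Fix a bounded exact complex $F$ of finite dimensional $k$-vector spaces, in homological degrees $\ge0$. Put $r_i=\dim F_i$, and fix an integer $N$ with $N\ge r_i+n$ for all $i$. Let
\[
Y=\P^{N-1}\times\prod_i\Gr(r_i,N),
\]
let $Q_i$ be the tautological quotient bundle of rank $r_i$, and let $\sE_i=Q_i\otimes\sO_{\P^{N-1}}(-1)$.

Let $\pi:Y^+\to Y$ be the scheme of differentials on the graded bundle $(\sE_i)$. This is a closed subscheme of a vector bundle over $Y$, and it carries a universal complex $\sE$. Let $U\subset Y^+$ be the open subscheme on which $\sE$ is exact. The group $G=\GL_N\times\prod_i\GL_N$ acts on $Y$, $Y^+$ and $U$, and $\sE$ is equivariant.

\begin{lemma}\label{lem:Universal}
The scheme $U$ is smooth, and $G$ acts transitively on its geometric points. The group $\CH^n(U)$ is torsion-free, and the product map
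\[
k^\times\otimes\CH^{n-1}(U)\to H^{2n-1}(U,\Z(n))
\]
is surjective.
\end{lemma}

\begin{proof}
An exact complex of vector bundles of ranks $r_i$ is locally isomorphic to $F\otimes\sO$. Hence $U=\P^{N-1}\times(P/H)$, where $H=\operatorname{Aut}(F)$ and $P\subset\prod_i\Hom(k^N,F_i)$ is the open set of tuples of surjections. This proves the first assertion.

The group $H$ is the semi-direct product of a split unipotent group and $H_0=\prod_i\GL_{b_i}$, where the $b_i$ are the ranks of the differentials of $F$. So $P/H_0\to P/H$ is a Zariski locally trivial fibration in affine spaces.

We finish with the double fibration argument of \cite{Totaro}. Let $P'$ be the set of tuples of surjections in $\prod_i\Hom(k^N,k^{b_i})$. The scheme $(P\times P')/H_0$ is open, with complement of codimension $>n$, in a vector bundle over $P/H_0$. The same holds over $P'/H_0=\prod_i\Gr(b_i,N)$. By (M2) and homotopy invariance, the motivic cohomology of $U$ in weights $\le n$ agrees with that of $\P^{N-1}\times\prod_i\Gr(b_i,N)$, compatibly with multiplication by $k^\times$. Both remaining assertions hold for this cellular variety.
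\end{proof}

The class $\xi=\sum_i(-1)^i[\sE_i]\in K_0(Y)$ has rank zero. On the smooth variety $Y$, the $\gamma$-filtration is contained in the filtration by codimension of support \cite[V, \S3]{FL}. We may therefore fix a closed subset $Z\subset Y$ of codimension $\ge n$ and a lifting $x\in K_0^Z(Y)$ of $\gamma^n(\xi)$.

On $Y^+$ we now have two liftings of $\pi^*\gamma^n(\xi)$ to classes with supports, namely $\pi^*x$ and $\gamma^n(\sE)\in K_0^{Y^+\setminus U}(Y^+)$. The next result joins them by a rational equivalence, up to an error that will not affect cycles.

\begin{proposition}\label{prop:Universal}
There are closed subsets $B\subset Y^+$ and $D^+\subset Y^+\times\P^1$, and a class $e^+\in K_0^{D^+}(Y^+\times\P^1)$, with the following properties.\\[5pt]
1. $B$ contains $Y^+\setminus U$ and $\pi^{-1}(Z)$, and $B$ is the fiber of $D^+$ over both $0$ and $\infty$.\\[2pt]
2. The fiber of $D^+$ over a geometric point $s$ of $\P^1$ meets $U$ in codimension $\ge n$ if $s\ne1$, and in codimension $\ge n-1$ if $s=1$.\\[2pt]
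3. Set $y=e^+_0-e^+_\infty-\pi^*x+\gamma^n(\sE)\in K_0^B(Y^+)$. Then
\[
\ch_n(y)=\partial\Bigl(\sum_l c_l\cdot\eta_l\Bigr)
\]
for some $c_l\in k^\times$ and $\eta_l\in H^{2n-2}(Y^+\setminus B,\Q(n-1))$. Here $\partial$ is the boundary map in the localization sequence.
\end{proposition}

\begin{proof}
The map $U\to Y$ is an equivariant map of homogeneous spaces, so it is flat. Thus $z=\cyc(\pi^*x|_U)$ is a well-defined codimension $n$ cycle on $U$. Since $\xi|_U=0$, the class of $\pi^*x$ in $K_0(U)$ is zero. Hence $z$ is torsion in $\CH^n(U)$, and so it is zero there by Lemma~\ref{lem:Universal}. Write
\[
z=\sum_j\Div(\phi_j),\qquad \phi_j\in k(W_j)^\times,
\]
with $W_j\subset U$ integral of codimension $n-1$. A function algebraic over $k$ has divisor zero, so we may assume that each $\phi_j$ is transcendental over $k$.

Choose a closed subset $Z'\subset U$ of codimension $\ge n$, containing $U\cap\pi^{-1}(Z)$, such that each $\phi_j$ is a unit on $W_j^\circ=W_j\setminus Z'$. Put $U^\circ=U\setminus Z'$ and $B=Y^+\setminus U^\circ$. Let $\Gamma_j\subset W_j^\circ\times\P^1$ be the graph of $\phi_j$, and set
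\[
D^\circ=\bigcup_j\bigl(\Gamma_j\cup(W_j^\circ\times1)\bigr),\qquad D^+=D^\circ\cup(B\times\P^1).
\]
Properties (1) and (2) hold by construction.

Both $\Gamma_j$ and $W_j^\circ\times1$ are divisors of sections of $\sO(1)$ on $W_j^\circ\times\P^1$. Therefore
\[
e^\circ=\sum_j\bigl([\sO_{\Gamma_j}]-[\sO_{W_j^\circ\times1}]\bigr)\in K_0^{D^\circ}(U^\circ\times\P^1)
\]
vanishes in $K_0(U^\circ\times\P^1)$, and so it is the boundary of a $K_1$-class on
\[
(U^\circ\times\P^1)\setminus D^\circ=(Y^+\times\P^1)\setminus D^+.
\]
Let $e^+$ be the boundary of this same class in $K_0^{D^+}(Y^+\times\P^1)$. It restricts to $e^\circ$.

On the smooth variety $U\times\P^1$, the cycle of $e^+$ is $\sum_j(\overline\Gamma_j-W_j\times1)+z'\times\P^1$ for some cycle $z'$ supported in $Z'$. Hence $e_0^+-e_\infty^+$ has cycle $\sum_j\Div(\phi_j)=z$ on $U$, and $\cyc(y|_U)=0$.

The class $y$ vanishes in $K_0(Y^+)$, so $\ch_n(y)=\partial u$ for some $u\in H^{2n-1}(U^\circ,\Q(n))$. The boundary of $u$ in $H^{2n}_{Z'}(U,\Q(n))$ is $\cyc(y|_U)=0$, so $u$ extends to $U$. Property (3) now follows from Lemma~\ref{lem:Universal}.
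\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RR}]
We may assume that $X$ is connected. By Lemma~\ref{lem:Heller}, we can represent $a$ by a complex of vector bundles $E$, exact off $V$, whose underlying graded bundle also underlies an exact complex $E'$. After an even shift, both lie in degrees $\ge0$. Let $r_i$ be the rank of $E_i$. Since $E'$ is exact, there is an exact complex $F$ of vector spaces with these dimensions.

Choose a very ample line bundle $L$ such that all $E_i\otimes L$ are globally generated. For $N$ large, a choice of $N$ generating sections of $L$ and of each $E_i\otimes L$ gives a morphism $X\to Y$. The two differentials lift it to morphisms $f,f':X\to Y^+$ with
\[
\pi f=\pi f',\quad f^*\sE\cong E,\quad f'^*\sE\cong E',\quad f(X\setminus V)\subset U,\quad f'(X)\subset U.
\]
These properties persist if we replace $(f,f')$ by $(gf,gf')$ with $g\in G(k)$.\\[5pt]
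{\bf Step 1.} General position. Let $T$ be one of the given subsets, or one of the sets $S\times(\P^1\setminus\{1\})$, $S\times0$, $S\times\infty$ with $S\in\sS$. Let $(t,s)$ be a geometric point of $T$ with $t\notin V$. By transitivity and Proposition~\ref{prop:Universal}(2), the set of $g$ with $(gf(t),s)\in D^+$ has codimension $\ge n$ in $G$.

Counting dimensions in $G\times T$, we see that for general $g$ the inverse image of $D^+$ has codimension $\ge n$ in $T\setminus(V\times\P^1)$. Since $V\times\P^1$ meets $T$ in codimension $\ge n$, the same bound holds in $T$. For $S\times1$ the same count gives codimension $\ge n-1$, which is codimension $\ge n$ in $S\times\P^1$. All of this applies equally to $f'$.

As $G(k)$ is dense in $G$, we may therefore assume that
\[
D=(f\times\mathrm{id})^{-1}(D^+)\cup(f'\times\mathrm{id})^{-1}(D^+)
\]
satisfies all the required codimension conditions. In particular, $\codim_\sS f^{-1}(B)\ge n$, and likewise for $f'$.\\[5pt]
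{\bf Step 2.} The error term has no cycle. Let $B'=f^{-1}(B)\cap X_\reg$. By Proposition~\ref{prop:Universal}(3), the restriction of $\ch_n(f^*y)$ to $X_\reg$ is $\pm\sum_lc_l\cdot\partial(f^*\eta_l)$. Each $\partial(f^*\eta_l)$ lies in $H^{2n-1}_{B'}(X_\reg,\Q(n-1))$, which is zero by (M2). Hence $\cyc(f^*y)=0$, and similarly $\cyc(f'^*y)=0$.\\[5pt]
{\bf Step 3.} Conclusion. Using Lemma~\ref{lem:Gamma} and the exactness of $E'$, the two identities of Step 2 read
\begin{align*}
\cyc(f^*e_0^+)-\cyc(f^*e^+_\infty)&=\cyc((\pi f)^*x)-(-1)^{n-1}(n-1)!\cdot\cyc(a),\\
\cyc(f'^*e_0^+)-\cyc(f'^*e^+_\infty)&=\cyc((\pi f')^*x).
\end{align*}
Since $\pi f=\pi f'$, the class
\[
e=(-1)^{n-1}\bigl((f'\times\mathrm{id})^*e^+-(f\times\mathrm{id})^*e^+\bigr)
\]
has the required boundary.
\end{proof}

\section{Purity for supports in general position}

\begin{proposition}\label{prop:Purity}
Let $X$ be a variety. For sufficiently fine $\sS$, the following holds for all $n$ and all affine spaces $M$. Suppose that a closed subset $V\subset X\times M$ meets $S\times M$ in codimension $\ge n$ for each $S\in\sS$. Then
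\[
H^j_V(X\times M,\Q(n)^\cdh)=0\quad\text{for }j<2n,
\]
and restriction to $X_\reg\times M$ is injective on $H^{2n}_V(X\times M,\Q(n)^\cdh)$.
\end{proposition}

\begin{proof}
For an $X$-scheme $T$, let $h^j(T)$ be the degree $j$ cohomology of $T\times M$ with coefficients in $\Q(n)^\cdh$ and supports in the inverse image of $V$. It depends only on $T_{\mathrm{red}}$. We prove the following statement by induction on $\dim T$.
\begin{enumerate}
\item[$(*)$] Let $T^\circ\subset T$ be open and dense. For sufficiently fine $\sS$, and all $n$, $M$, $V$ as above, we have $h^j(T)=0$ for $j<2n$, and $h^{2n}(T)\to h^{2n}(T^\circ)$ is injective.
\end{enumerate}
Each step involves only finitely many $X$-schemes, none depending on $n$, $M$ or $V$, so we may refine $\sS$ as we go.\\[5pt]
{\bf Step 1.} Suppose that $T$ is smooth. Apply Lemma~\ref{lem:Refine}(1) to the components of $T$ and of $T\setminus T^\circ$. The support then has codimension $\ge n$ in $T\times M$, and all of its codimension $n$ points lie in $T^\circ\times M$. So $(*)$ follows from (M2) and (M3).\\[5pt]
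{\bf Step 2.} If $q:T'\to T$ is finite, flat and surjective, then $q^*:h^j(T)\to h^j(T')$ is injective. Indeed, on $KH$ with supports, $q_*q^*$ is multiplication by $[q_*\sO_{T'}]$. This is a unit in $K_0(T)_\Q$, because classes of rank zero are nilpotent. By (M3), $h^j$ is a natural summand of rational $KH$ with supports.\\[5pt]
{\bf Step 3.} Let $T'\to T$ be proper, and an isomorphism over a dense open set whose inverse image is dense. Let $Z\subset T$ and $Z'\subset T'$ be the complements of these open sets. By cdh descent we have the exact sequence
\[
h^{j-1}(Z')\to h^j(T)\to h^j(T')\oplus h^j(Z)\to h^j(Z'),
\]
and by induction $(*)$ holds for $Z$ and $Z'$. Thus $h^j(T)\cong h^j(T')$ for $j<2n$.

The map $Z'\to Z$ is surjective. Spreading out a closed point of each generic fiber gives a dense open $Z^\circ\subset Z$ and a finite flat surjection onto $Z^\circ$ that factors through $Z'$. By $(*)$ for $Z$ and Step 2, the map $h^{2n}(Z)\to h^{2n}(Z')$ is injective. The exact sequence now shows that $h^{2n}(T)\to h^{2n}(T')$ is injective.\\[5pt]
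{\bf Step 4.} Let $T$ be reduced. By \cite{deJong}, applied to each component, there is a projective alteration $T_3\to T$ with $T_3$ smooth. By \cite[Th\'eor\`eme 5.2.2]{RG}, there is a blow-up $T_1\to T$ for which the strict transform $T_2\to T_1$ of $T_3$ is finite, flat and surjective. Step 3 applies to $T_1\to T$ and to $T_2\to T_3$. For $j<2n$ we obtain
\[
h^j(T)\cong h^j(T_1)\hookrightarrow h^j(T_2)\cong h^j(T_3)=0.
\]
The map $h^{2n}(T)\to h^{2n}(T_2)$ is injective and factors through $h^{2n}(T_3)$. Hence $h^{2n}(T)\to h^{2n}(T_3)$ is injective. A class that vanishes on $T^\circ$ vanishes on a dense open subset of $T_3$, so it is zero by Step 1.
\end{proof}

In characteristic zero we must also control the complex $C(n)$ of (M4). The proof below uses the familiar principle that a composite of $n$ maps, each zero on the graded pieces of an $n$-step filtration, is zero.

\begin{proposition}\label{prop:Affine}
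Suppose that $k$ has characteristic zero and that $n\ge1$. Assume that $X_\sing$ is affine, or that $n=1$, or that $n>\dim X_\sing$. For sufficiently fine $\sS$, and all $V$ with $\codim_\sS V\ge n$, the map
\[
H^{2n}_V(X,C(n))\to H^{2n}(X,C(n))
\]
is zero.
\end{proposition}

\begin{proof}
The complex $C(n)$ vanishes on smooth schemes, so we may replace $V$ by $V\cap X_\sing$. If $n>\dim X_\sing$, this set is empty and we are done.\\[5pt]
{\bf Step 1.} The graded pieces of $C(n)$. Write $X=X_0\times_{k_0}k$ with $k_0$ finitely generated over $\Q$. Choose a cubical hyperresolution of $X_0$ \cite{GNPP}, and let $\epsilon:X_\bullet\to X$ be its base change. On smooth schemes, the cdh and Zariski cohomology of $\Omega^i_{-/\Q}$ agree \cite[\S2]{CHW}. The Hodge filtration therefore gives $C(n)$, on the Zariski site of $X$, a filtration
\[
C(n)=C^0\leftarrow C^1\leftarrow\dots\leftarrow C^n=0
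\]
whose graded pieces are the complexes of $\sO_X$-modules
\[
\sG^i=\cone\bigl(\Lambda^iL_{X/\Q}\to R\epsilon_*\Omega^i_{X_\bullet/\Q}\bigr)[-i-2],\qquad0\le i<n.
\]

Choose a splitting $\Omega^1_{k/\Q}=(k\otimes_{k_0}\Omega^1_{k_0/\Q})\oplus W$. For $T=T_0\times_{k_0}k$ it gives a decomposition
\[
L_{T/\Q}\simeq(k\otimes_{k_0}L_{T_0/\Q})\oplus(W\otimes_k\sO_T),
\]
natural in $T_0$. Thus $\sG^i$ is a finite direct sum of complexes, each of which is a shift of the base change of an analogous complex on $X_0$, tensored with an exterior power of $W$. The complexes on $X_0$ have coherent cohomology, since $X_0$ is essentially of finite type over $\Q$.

It follows that each cohomology sheaf $\sH^q(\sG^i)$ is a direct sum of copies of finitely many coherent sheaves supported in $X_\sing$. Let $\sF$ be the direct sum of the coherent sheaves that occur in this way for $0\le i<n$ and $n\le q\le2n$. We take $\sS$ so fine that Lemma~\ref{lem:Refine}(2) holds for $\sF$.

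If $n=1$, then $C(1)=\sG^0$ lies in degrees $\ge2$, because $X$ is reduced. Hence $H^2_V(X,C(1))=H^0_V(X,\sH^2(\sG^0))$, which is zero by the depth condition. From now on we assume that $X_\sing$ is affine.\\[5pt]
{\bf Step 2.} A flag of supports. The sheaf $\sF$ is a module on an affine closed subscheme $\Sigma$ with underlying set $X_\sing$, and it has depth $\ge n$ along $V$. So there are functions $f_1,\dots,f_n$ on $\Sigma$, vanishing on $V$, such that $f_r$ is a non-zero-divisor on $\sF/(f_1,\dots,f_{r-1})\sF$ for each $r$. Let $V_r\subset\Sigma$ be the zero set of $f_1,\dots,f_r$. Then
\[
V\subset V_n\subset\dots\subset V_0=X_\sing.
\]
We have
\begin{equation}\label{eqn:LocalCoh}
H^p_{V_r}(X,\sH^q(\sG^i))=0\quad\text{if }p>r,\quad\text{or if }p<r\text{ and }n\le q\le2n.
\end{equation}
The first case holds because every thickening of $X_\sing$ is affine and $V_r$ is cut out in it by $r$ equations. The second holds by the choice of $f_1,\dots,f_n$.

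We claim that, for $1\le r\le n$, the map
\begin{equation}\label{eqn:Ghost}
H^{2n}_{V_r}(X,\sG^i)\to H^{2n}_{V_{r-1}}(X,\sG^i)
\end{equation}
is zero. The second case of \eqref{eqn:LocalCoh} gives $H^{2n}_{V_r}(X,\tau^{>2n-r}\sG^i)=0$, so each class in the source comes from $\tau^{\le2n-r}\sG^i$. The first case gives $H^{2n}_{V_{r-1}}(X,\tau^{\le2n-r}\sG^i)=0$, which proves the claim. (The hypercohomology spectral sequences converge because $X$ has finite cohomological dimension.)\\[5pt]
{\bf Step 3.} Take a class in $H^{2n}_{V_{n-i}}(X,C^i)$ with $0\le i<n$. By \eqref{eqn:Ghost}, its image in $H^{2n}_{V_{n-i-1}}(X,C^i)$ lifts to $H^{2n}_{V_{n-i-1}}(X,C^{i+1})$. Starting with a class in $H^{2n}_V(X,C(n))$ and repeating this $n$ times, we find that its image in $H^{2n}(X,C(n))$ comes from $C^n=0$.
\end{proof}

\section{The Chow ring}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
For $n=0$, both sides consist of the locally constant functions on $X$. Assume that $n\ge1$.

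Given $\alpha\in H^{2n}(X,\Q(n))$, use Lemma~\ref{lem:Move} to lift it to a class
\[
a\in H^{2n}_V(X,\Q(n))\subset K_0^V(X)_\Q,\qquad\codim_\sS V\ge n,
\]
and let $\rho_n(\alpha)$ be the class of $\cyc(a)$. A non-zero multiple of the difference of two liftings comes from an integral class that vanishes in $K_0(X)$. So $\rho_n$ is well defined, by Theorem~\ref{thm:RR}. By \eqref{eqn:CycCh} it sends $\ch_n(E)$ to the class of $\cyc(E)$, and hence it is surjective. Uniqueness follows from Lemma~\ref{lem:Move}.

Now let $\sS$ be sufficiently fine, and suppose that $\rho_n(\alpha)=0$. Then $\cyc(a)=\cyc(e_0-e_\infty)$ for some $e\in K_0^D(X\times\P^1)_\Q$ with $\codim_{\sS'}D\ge n$. Replacing $a$ by $a-\ch_n(e_0-e_\infty)$ and enlarging $V$, we may assume that $\cyc(a)=0$. This means that $a$ vanishes on $X_\reg$. By Proposition~\ref{prop:Purity}, the image of $a$ in $H^{2n}_V(X,\Q(n)^\cdh)$ is zero.

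In positive characteristic, (M3) now gives $a=0$. In characteristic zero, $a$ comes from $H^{2n}_V(X,C(n))$, so $\alpha=0$ in cases (b) and (c) by Proposition~\ref{prop:Affine}.

It remains to construct the integral class in characteristic zero. Fix a cubical hyperresolution $X_\bullet\to X$, and take $\sS$ so fine that Lemma~\ref{lem:Refine}(1) holds for all components of its terms $X_I$. Let $\Lambda$ be $\Z$ or $\Q/\Z$, and suppose that $\codim_\sS V\ge n$. By (M2) and the descent spectral sequence, $H^j_V(X,\Lambda(n)^\cdh)$ vanishes for $j<2n$. For $j=2n$ it embeds in $\bigoplus_IZ^n(X_I)\otimes\Lambda$. Moreover $\Q/\Z(n)=\Q/\Z(n)^\cdh$, since $C(n)$ is a complex of $\Q$-vector spaces.

Let $E$ be a perfect complex supported in $V$. The pullback of $\ch_n(E)$ to each $X_I$ is an integral cycle, so $\ch_n(E)$ maps to zero in $H^{2n}_V(X,\Q/\Z(n))$. It therefore lifts to a class $\operatorname{cl}(E)\in H^{2n}_V(X,\Z(n))$. The lifting is unique, because $H^{2n-1}_V(X,\Q/\Z(n))=0$.

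If $\cyc(E)=0$, then $\operatorname{cl}(E)$ vanishes in the torsion-free group $H^{2n}_V(X,\Z(n)^\cdh)$, by Proposition~\ref{prop:Purity}. Hence it vanishes in $H^{2n}(X,\Z(n))$, by Proposition~\ref{prop:Affine}. This defines a homomorphism $Z^n(X,\sS)\to H^{2n}(X,\Z(n))$.

The liftings $\operatorname{cl}(e)$ exist on $X\times\P^1$ for the same reason. By uniqueness they restrict to $\operatorname{cl}(e_0)$ and $\operatorname{cl}(e_\infty)$. The projective bundle formula then shows that our homomorphism kills $R^n(X,\sS)$.
\end{proof}

\begin{proof}[Proof of the Corollary]
By (M1) and Theorem~\ref{thm:Main}, the maps $\rho_n$ identify $K_0(X)_\Q$ with $\CH^*(X,\sS)_\Q$, compatibly with refinement of $\sS$. Transport the products and pullbacks through this isomorphism.

To see that the product is given by intersection, let $a$ and $a'$ be classes of weights $n$ and $m$, with supports $V$ and $V'$ such that
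\[
\codim_\sS V\ge n,\qquad\codim_\sS V'\ge m,\qquad\codim_\sS(V\cap V')\ge n+m.
\]
The product of the classes of $\cyc(a)$ and $\cyc(a')$ is represented by $\cyc(aa')$. This is the closure of the usual intersection cycle on $X_\reg$. Any two classes have such representatives: choose $a$ first, and then apply Lemma~\ref{lem:Move} after adding to $\sS$ the components of the sets $V\cap S$. This proves (1).

For (2), the $n$th step of the $\gamma$-filtration on $K_0(X)_\Q$ is the sum of the eigenspaces of weight $\ge n$. By Lemma~\ref{lem:Move} it lies in the span in question. Conversely, suppose that $\codim_\sS\operatorname{supp}E\ge n$ and that $m<n$. The codimension $m$ cycle of $E$ is zero, so $\rho_m(\ch_m(E))=0$, and hence $\ch_m(E)=0$.
\end{proof}

\section{Higher Chow groups}\label{sec:Higher}

Let $\Delta^i\cong\A^i$ be the algebraic $i$-simplex. Let $\sS_i$ be the stratification of $X\times\Delta^i$ by the sets $S\times\tau$, where $S\in\sS$ and $\tau$ is a face of $\Delta^i$, possibly $\Delta^i$ itself. We define
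\[
z^n(X,\sS;i)=Z^n(X\times\Delta^i,\sS_i).
\]
The cosimplicial structure maps send faces onto faces by affine-linear surjections, so pullback preserves the condition on supports. As in Remarks~\ref{rem:Basic}(1), pullback of complexes induces the usual pullback of cycles. Thus $z^n(X,\sS;\bullet)$ is a simplicial subgroup of Bloch's $z^n(X,\bullet)$.

As in the smooth case \cite{Bloch,L94}, we prove Theorem~\ref{thm:Higher} by reducing to $K_0$ of a union of faces.

\begin{proof}[Proof of Theorem~\ref{thm:Higher}]
For $n=0$ the simplicial group is constant, with value the locally constant integer-valued functions on $X$. The assertion follows, since $\Z(0)$ is cdh cohomology with coefficients in $\Z$ \cite[Theorem 1.1]{EM}.

Assume that $n\ge1$, and take $\sS$ as in Proposition~\ref{prop:Purity}. By (M3) we have $\Q(n)=\Q(n)^\cdh$. We omit these coefficients from the notation and write $z_\bullet=z^n(X,\sS;\bullet)_\Q$.

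Fix $i\ge0$. Let $X'=X\times\partial\Delta^{i+1}$, where $\partial\Delta^{i+1}$ is the union of the proper faces. This is a variety, and we stratify it by the sets $S\times\tau$ that it contains. Below, $V$ ranges over the closed subsets of $X'$ that meet these strata in codimension $\ge n$.

Let $\mathcal M$ be the group of simplicial maps $\partial\Delta[i+1]\to z_\bullet$. Its elements are the compatible families of Cartier cycles, with $\Q$-coefficients, on the faces of $X'$. As for any simplicial abelian group, evaluation on the fundamental cycle of $\partial\Delta[i+1]$ gives
\begin{equation}\label{eqn:Matching}
\operatorname{coker}(z_{i+1}\to\mathcal M)\cong H_i(z_\bullet).
\end{equation}
On the other hand, descent for closed covers and homotopy invariance give
\begin{equation}\label{eqn:Sphere}
\operatorname{coker}\bigl(H^{2n}(X\times\Delta^{i+1})\to H^{2n}(X')\bigr)\cong H^{2n-i}(X).
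\end{equation}
We show that these two cokernels are isomorphic.\\[5pt]
{\bf Step 1.} The comparison map. By Proposition~\ref{prop:Purity}, the groups $H^j_V(X\times\tau)$ vanish for $j<2n$, and $H^{2n}_V(X\times\tau)$ embeds in $Z^n(X\times\tau)_\Q$. By (M1) and \eqref{eqn:CycCh}, its image is that of $K_0^V(X\times\tau)_\Q$.

The spectral sequence for the closed cover of $X'$ by its faces identifies $H^{2n}_V(X')$ with the compatible families of classes in the groups $H^{2n}_V(X\times\tau)$. A union of allowed supports on the separate faces is an allowed support on $X'$. Taking cycles therefore gives an isomorphism
\[
\operatorname{colim}_VH^{2n}_V(X')\xrightarrow{\ \sim\ }\mathcal M.
\]
Forgetting supports defines $\psi:\mathcal M\to H^{2n}(X')$. It induces a map from the cokernel in \eqref{eqn:Matching} to the cokernel in \eqref{eqn:Sphere}, and this map is surjective by Lemma~\ref{lem:Move}.\\[5pt]
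{\bf Step 2.} Injectivity. Take $m\in\mathcal M$ such that $\psi(m)$ comes from $H^{2n}(X\times\Delta^{i+1})=H^{2n}(X)$. Using Lemma~\ref{lem:Move} on $X$, we may subtract a family pulled back from $X$ and assume that $\psi(m)=0$. After multiplying by a non-zero integer, we have $m=\cyc(a)$ for some $a\in K_0^V(X')$ that vanishes in $K_0(X')$.

Identify $\Delta^1$ with $\P^1\setminus\{1\}$, with vertices $0$ and $\infty$. Let $\sigma$ range over the affine spans of the simplices in the standard triangulation of $\partial\Delta^{i+1}\times\Delta^1$. Each $\sigma$ maps onto a face of $\partial\Delta^{i+1}$ by an affine-linear surjection, so $S\times\sigma$ meets $V\times\P^1$ in codimension $\ge n$. Theorem~\ref{thm:RR} thus gives a class $e$ on $X'\times\P^1$, whose support meets every $S\times\sigma$ in codimension $\ge n$, such that
\[
(n-1)!\cdot m=\cyc(e_0)-\cyc(e_\infty).
\]

Pulling $e$ back along the simplices of the triangulation and taking cycles defines a simplicial map $\partial\Delta[i+1]\times\Delta[1]\to z_\bullet$. This is a homotopy from $\cyc(e_0)$ to $\cyc(e_\infty)$. These two elements of $\mathcal M$ therefore have the same image in $H_i(z_\bullet)$, and so the image of $m$ is zero.

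The formula for $K_i(X)_\Q$ follows from (M1).
\end{proof}

\section{A normal crossing threefold}

\begin{proof}[Proof of Theorem~\ref{thm:Example}]
Let $C_1$ and $C_2$ be elliptic curves, and set
\[
A=C_1\times C_2,\qquad C=(C_1\times0)\cup(0\times C_2)\subset A,\qquad X=C\times A.
\]
The curve $C$ has a single node, so $X$ is a projective normal crossing threefold. For $t\in A(k)$ and $i,j\in\{0,1\}$, define
\[
g_{ij}:C\to A,\qquad g_{ij}(u,v)=(iu,jv)+t,
\]
and let $\Gamma_{ij}\subset X$ be the graph of $g_{ij}$.

Each $\Gamma_{ij}$ is a section of the smooth morphism $X\to C$, so it is a reduced local complete intersection of codimension two. It is also the fiber over $t$ of the morphism
\[
X\to A,\qquad((u,v),w)\mapsto w-(iu,jv).
\]
Hence, for general $t$, all four curves meet the members of a given stratification properly.

The restriction of $g_{ij}$ to $C_1\times0$ depends only on $i$, and its restriction to $0\times C_2$ depends only on $j$. Therefore $\Gamma_{00}+\Gamma_{11}=\Gamma_{01}+\Gamma_{10}$ as cycles. It remains to show that
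\[
\delta=\sum_{i,j}(-1)^{i+j}[\sO_{\Gamma_{ij}}]\in K_0(X)
\]
has $\ch_2(\delta)\ne0$.

We use the degree two part $h:K_0(T)_\Q\to H^2(T,\Omega^2_{T/k})$ of the Chern character in Hodge cohomology, defined by the Atiyah class. It is natural in $T$ and satisfies $h\circ\psi^m=m^2h$, as one checks on Grassmannians. So $h=h\circ\ch_2$, and it suffices to show that $h(\delta)\ne0$.

Let $\Delta_A\subset A\times A$ be the diagonal. Then $h(\sO_{\Delta_A})$ is the Hodge class of $\Delta_A$. Its K\"unneth component in $H^0(A,\Omega^2_A)\otimes H^2(A,\sO_A)$ is $\omega\otimes\eta$, where $\omega$ and $\eta$ are both non-zero.

Since $\Delta_A$ is flat over the first factor, $[\sO_{\Gamma_{ij}}]=(g_{ij}\times\mathrm{id})^*[\sO_{\Delta_A}]$. The component of $h(\delta)$ in $H^0(C,\Omega^2_C)\otimes H^2(A,\sO_A)$ is therefore
\[
\sum_{i,j}(-1)^{i+j}g_{ij}^*(\omega)\otimes\eta.
\]
The maps $g_{00}$, $g_{01}$ and $g_{10}$ factor through a point or a smooth curve, so they pull $\omega$ back to zero. As $\omega$ is translation invariant, $g_{11}^*\omega=\omega|_C$. The form $\omega$ generates $\Omega^2_A$, so $\omega|_C$ generates $\Omega^2_C$. If $xy=0$ is a local equation of $C$ at the node, then the stalk of $\Omega^2_C$ there is $k\cdot dx\wedge dy\ne0$. Hence $h(\delta)\ne0$.

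Finally, $\rho_2(\ch_2(\delta))$ is the class of the zero cycle, so $\rho_2$ is not injective.
\end{proof}

\end{document}
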